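\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ddt}{\frac{d}{dt}}

\begin{document}

\title{\textbf{Blow-up rates for the Yang--Mills flow near the minimal energy on closed four-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $SU(2)$ Yang--Mills flow on a closed simply connected four-manifold with $b^+\ge1$, for initial data of nearly minimal energy. In charge one, and for an open dense set of metrics, we prove a trichotomy. A solution converges smoothly to an instanton, or bubbles at one point with curvature growing like $t$, or bubbles at one point with curvature growing like $\sqrt t$. Both rates occur, and the exact constants are given by the self-dual harmonic forms. For regular metrics with $b^+=1$ whose harmonic form has no zeros, we obtain the sharp concentration rate in every charge.
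\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth, closed, oriented, simply connected Riemannian four-manifold, and let $P\to M$ be an $SU(2)$-bundle of charge $c_2(P)=k\ge1$. We consider the Yang--Mills flow
\begin{equation}\label{eq:flow}
\partial_tA=-D_A^*F_A
\end{equation}
with smooth initial data. With the norms $|\xi|^2=-\operatorname{tr}\xi^2$ on $\g=\mathfrak{su}(2)$ and $|F|^2=\sum_{i<j}|F_{ij}|^2$, the energy is
\[
\int_M|F_A|^2=8\pi^2k+2\int_M|F_A^+|^2 .
\]
The connections with $F_A^+=0$ are called instantons. Struwe \cite{St94} constructed weak solutions of \eqref{eq:flow}, Schlatter \cite{Sch} analyzed their bubbling along sequences of times, and Waldron \cite{W19} proved that solutions stay smooth for all time. Thus the only singularities are at $t=\infty$, and the problem is to find where and how fast they form.

Much is known about when there is no singularity. Waldron \cite{W16} proved that if $\|F^+\|_{L^2}$ is small and some Uhlenbeck limit of the flow is an instanton with vanishing second cohomology, then the flow converges smoothly and exponentially. On $S^4$, Dayaprema--Waldron \cite{DaW} obtained convergence below an explicit energy threshold. For integrable connections on K\"ahler surfaces, Daskalopoulos--Wentworth \cite{DW04,DW07} identified the limit and the bubbling set algebraically, and Lam \cite{Lam} studied the asymptotics when the limit is smooth. Particular solutions that blow up in infinite time were constructed by Waldron \cite{W14} under symmetry and by Sire--Wei--Zheng \cite{SWZ} on $\R^4$.

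However, when $b^+\ge1$ the trivial connection has second cohomology $\cH^+\otimes\g\ne0$, where $\cH^+$ is the space of self-dual harmonic two-forms. Then \cite{W16} does not prevent all the energy from concentrating. The elliptic counterpart is the obstruction to gluing instantons studied by Taubes \cite{T84} and Donaldson \cite{D86}. In fact, for a generic metric with $b^+\ge2$ there is no instanton of charge one, since the moduli space has dimension $5-3b^+<0$; see \cite[\S4.3]{DK}. To our knowledge, neither the convergence of the concentration points nor the rate of concentration has been established for such flows on a general Riemannian manifold. These are the questions we address.

Let $\om_1,\dots,\om_{b^+}$ be an $L^2$-orthonormal basis of $\cH^+$, and set
\[
K(x)=\sum_\alpha|\om_\alpha(x)|^2 .
\]
We write $\om=\om_1$ when $b^+=1$. We will use the condition
\begin{itemize}
\item[(H)] either $K>0$ on $M$, or $b^+=1$ and $\om$ is transverse to the zero section of $\Lambda^+$.
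\end{itemize}
It holds for every K\"ahler metric, and for an open dense set of metrics on every $M$ with $b^+\ge1$ (Lemma \ref{lem:generic}).

The \emph{scale} $\la$ of a connection is the least radius for which some $k$ closed balls of that radius together carry energy at least $8\pi^2k-4\pi^2$. If $k=1$, we denote by $x$ any center of such a ball. We write $f\sim h$ if $f/h\to1$, and $f\asymp h$ if $f/h$ stays between two positive constants.

\begin{thm}\label{thm:one}
Let $k=1$ and assume \textup{(H)}. There is $\e_0>0$, depending only on $(M,g)$, such that every solution of \eqref{eq:flow} with $\|F^+(0)\|_{L^2}\le\e_0$ satisfies exactly one of the following as $t\to\infty$.
\begin{itemize}
\item[(i)] $A(t)$ converges in $C^\infty$ to an instanton.
\item[(ii)] $|F(t)|^2\rightharpoonup8\pi^2\delta_p$ for a point $p$ with $K(p)>0$, and
\[
\la(t)\sim\big(4\pi^2K(p)\,t\big)^{-1/2},\qquad \dist(x(t),p)=o(\la),\qquad \|F^+\|_{L^2}\sim\frac1{2\sqrt{K(p)}\,t}.
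\]
\item[(iii)] $|F(t)|^2\rightharpoonup8\pi^2\delta_p$ for a point $p$ with $K(p)=0$, and
\[
\la(t)\sim\big(8\pi^2\sigma^2t\big)^{-1/4},\qquad \dist(x(t),p)\sim\la,\qquad \|F^+\|_{L^2}\sim2\pi^2\sigma\la^3,
\]
where $\sigma>0$ is one of the three singular values of $\nabla\om(p):T_pM\to\Lambda^+_p$.
\end{itemize}
In cases \textup{(ii)} and \textup{(iii)}, the connection rescaled by $\la(t)$ about $x(t)$ converges modulo gauge to the standard instanton on $\R^4$, and respectively
\[
\|F(t)\|_{L^\infty}\sim16\sqrt3\,\pi^2K(p)\,t,\qquad\quad \|F(t)\|_{L^\infty}\sim8\sqrt6\,\pi\sigma\sqrt t .
\]
Moreover, every point of $\{K>0\}$ occurs in \textup{(ii)}, and the points occurring in \textup{(iii)} are dense in $\{K=0\}$.
\end{thm}

In particular, for a generic metric with $b^+\ge2$, \emph{every} solution of charge one and nearly minimal energy blows up as in (ii).

In higher charge the bubbles may form clusters and towers. We call $g$ \emph{regular} if $D_I^*$ is injective on $\Omega^+(\operatorname{ad})$ for every nonflat $SU(2)$-instanton $I$ on $M$. Generic metrics are regular when $b^+\ge1$; see \cite[\S4.3]{DK}.

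\begin{thm}\label{thm:all}
Let $k\ge1$ be arbitrary. Assume that $b^+=1$, $K>0$ on $M$, and $g$ is regular. There is $\e_0>0$, depending only on $(M,g)$ and $k$, such that every solution of \eqref{eq:flow} with $\|F^+(0)\|_{L^2}\le\e_0$ satisfies exactly one of the following.
\begin{itemize}
\item[(i)] $A(t)$ converges exponentially in $C^\infty$ to an instanton.
\item[(ii)] There are a finite set $Z$, positive integers $k_p$ with sum $k$, and $\Theta\in(0,\infty)$, such that $|F(t)|^2\rightharpoonup8\pi^2\sum_{p\in Z}k_p\delta_p$ and
\[
t\int_M\dist(\cdot,Z)^2|F(t)|^2\to\Theta,\qquad t\,\|F^+(t)\|_{L^2}\to\frac{\sqrt\Theta}4,\qquad \la(t)\asymp t^{-1/2}.
\]
\end{itemize}
\end{thm}

Theorem \ref{thm:all} applies to generic metrics near any K\"ahler metric with $b^+=1$. No integrability of the connection is assumed. Both theorems apply, from some time on, to every solution whose energy tends to $8\pi^2k$. We do not treat higher charge when $b^+\ge2$ or when $\om$ has zeros.

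Our strategy comes from the work of Jin--Xiong \cite{JX} on the Sobolev critical fast diffusion equation. They follow the curvature defect $\mathcal R-r$ of the associated Yamabe flow. By an argument going back to Struwe \cite{St05}, they show that this defect is dominated by its component along an approximate kernel. They then evaluate that component by $n+1$ Pohozaev identities, which produce the Robin function. Here $F^+$ is the defect, $\cH^+\otimes\g$ is the approximate kernel, $K$ replaces the Robin function, and there are five Pohozaev identities.

Three points require a different treatment. First, we prove the domination by showing that the quotient $\|D^*F\|_{L^2}/\|F^+\|_{L^2}$ converges. This is a log-convexity argument in the spirit of Agmon--Nirenberg \cite{AN}. Second, we do not compare the solution with a family of approximate bubbles. We cut the bubbles out, put the rest in a global Coulomb gauge, and follow the moments of the energy density. This is why the inner structure of a bubble tree plays no role. Third, unlike the Robin function, $K$ may vanish, and this creates the second rate.

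We also prove {\L}ojasiewicz inequalities near concentrated connections, with exponents $3/2$ and $5/3$, and use them as in Simon \cite{Si}. Inequalities of this kind near bubbles were obtained for $H$-surfaces by Malchiodi--Rupflin--Sharp \cite{MRS} and for the Yamabe functional by Jin--Xiong--Zhou \cite{JXZ}. Pohozaev obstructions to the bubbling of Yang--Mills connections appear in Gauvrit \cite{Ga} and Waldron--Yin \cite{WY}.

Section \ref{sec:prelim} collects the known results that we need. Section \ref{sec:sd} treats the evolution of $F^+$. Section \ref{sec:bubble} contains the analysis of the bubbles and ends with the proofs of the two theorems.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_q$ for the $L^q$ norm, and set
\[
\e=\|F^+\|_2,\qquad \tau=\|D^*F\|_2,\qquad \nu=\tau/\e,
\]
with $\nu=0$ for an instanton. The Bianchi identity gives $D^*F=2D^*F^\pm$. Along the flow,
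\begin{equation}\label{eq:energy}
\partial_tF^+=-D^+D^*F,\qquad \ddt\e^2=-\tau^2,\qquad \dot\e=-\tfrac12\nu^2\e .
\end{equation}
We use the following standard facts.

\smallskip
\noindent\textbf{(F1)} \emph{Compactness} (\cite{U1,U2}, \cite[\S4.4]{DK}). Let $A_j$ be connections on $M$, or on rescalings of $M$ converging to $\R^4$, with bounded energy and with $F^+_j\to0$ locally uniformly. Then a subsequence converges modulo gauge in $W^{1,3}_{loc}$, away from a finite set, to a smooth instanton $I$. The measures $|F_j|^2$ converge to $|F_I|^2$ plus atoms on that set. The masses of the atoms and the energy of $I$ are integer multiples of $8\pi^2$. A finite energy instanton on $\R^4$ has a connection form near infinity with $|a|+|y||\nabla a|\le C|y|^{-3}$.

\smallskip
\noindent\textbf{(F2)} \emph{The standard instanton} (\cite[\S3.4]{DK}). Up to translation, dilation and gauge, there is one instanton on $\R^4$ of energy $8\pi^2$. On $\R^4\setminus\{0\}$ it has the connection form
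\begin{equation}\label{eq:bpst}
a_0=-\frac{\iota_ym}{\pi^2|y|^2(1+|y|^2)},
\end{equation}
where $m\in\Lambda^+\otimes\g$, viewed as a map $\Lambda^+\to\g$, is $2\pi^2$ times an isometry. Its energy density is $48(1+|y|^2)^{-4}$. Hence the unit ball carries half of the energy, and $\int|y|^2|F|^2=16\pi^2$.

\smallskip
\noindent\textbf{(F3)} \emph{Small energy regularity} (\cite[\S\S2--3]{W16}). There are $\e_1,\rho_0,C_1>0$ as follows. If $\e(0)\le\e_1$, then
\begin{equation}\label{eq:sup}
\|F^+(t)\|_\infty\le C_1\e(t-1)\qquad\text{for }t\ge1 .
\end{equation}
If $\rho\le\rho_0$ and all balls of radius $\rho$ carry energy at most $\kappa^2\le\e_1^2$ during $[t-\rho^2,t]$, then for all $l\ge0$,
\[
\|\nabla^lF(t)\|_\infty\le C_l\kappa\rho^{-2-l},\qquad \|\nabla^lD^*F(t)\|_\infty\le C_{l,\rho}\sup_{[t-\rho^2,t]}\tau .
\]

\smallskip
\noindent\textbf{(F4)} \emph{The {\L}ojasiewicz--Simon inequality} (\cite{FM}). Every instanton on $P$ has a $W^{1,3}$-neighborhood in which $\tau\ge c\,\e^{1+\gamma}$ for some $c>0$ and $\gamma\in(0,1)$.

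\begin{lem}\label{lem:gauge}
Every $SU(2)$-connection on $M$ with $\|F\|_2$ sufficiently small is gauge equivalent to $d+a$ on the trivial bundle, with $d^*a=0$ and $\|a\|_{W^{1,2}}\le C\|F\|_2$.
\end{lem}

\begin{proof}
Run the flow for unit time. By (F3), the curvature becomes uniformly small. Flat connections on $M$ are trivial, so by Uhlenbeck's compactness theorem \cite{U1} the connection at time one is $d+a'$ in some trivialization, with $a'$ uniformly small. The flow, followed by the segment $d+sa'$, joins the given connection to the product connection through connections with $L^2$-small curvature. Uhlenbeck's continuity method along this path gives the assertion. It is written out for $S^4$ in \cite[\S2.3]{DK}, and it uses only that $b_1=0$.
\end{proof}

For a vector field $X$, let $H_X$ be the trace-free symmetric part of $\nabla X$, acting on two-forms as a derivation. This action is symmetric and exchanges $\Lambda^+$ and $\Lambda^-$. For a self-dual form $\beta$ we have $(L_X\beta)^-=H_X\beta$. Put
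\[
\cP(X)=\int_M\ip{\iota_XF}{D^*F}.
\]

\begin{lem}\label{lem:stress}
Every connection satisfies $\cP(X)=2\int_M\ip{H_XF^+}{F^-}$. Along the flow, for every smooth function $\chi$,
\begin{equation}\label{eq:moment}
\ddt\int_M\chi|F|^2=2\cP(\nabla\chi)-2\int_M\chi|D^*F|^2 .
\end{equation}
\end{lem}

\begin{proof}
By the Bianchi identity, $D\iota_XF=\nabla_XF+(\nabla X)F$, where $\nabla X$ acts as a derivation. Pair this with $F$ and integrate. The first term gives $-\frac12\int\operatorname{div}X\,|F|^2$, which cancels the contribution of the trace of $\nabla X$. The skew part contributes nothing, and $\int\ip{H_XF}{F}=2\int\ip{H_XF^+}{F^-}$ remains. Formula \eqref{eq:moment} follows from $\partial_tF=-DD^*F$ and $D^*(\chi F)=\chi D^*F-\iota_{\nabla\chi}F$.
\end{proof}

A cutoff $\chi$ between concentric balls of radii $\rho$ and $2\rho$ has $\|\nabla^2\chi\|_2\le C$, independently of $\rho$. Hence, as in \cite{W16},
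\begin{equation}\label{eq:local}
\Big|\ddt\int_M\chi|F|^2\Big|\le C\|F^+\|_\infty+2\tau^2 .
\end{equation}

The next lemma is of the type proved by Donaldson \cite{D86} and Honda \cite{Ho}. We include a proof for convenience.

\begin{lem}\label{lem:generic}
If $b^+\ge1$, then \textup{(H)} holds for an open dense set of metrics.
\end{lem}

\begin{proof}
Openness is clear. Conformal structures near $g$ correspond to small bundle maps $\mu:\Lambda^+\to\Lambda^-$, whose graphs are the new self-dual bundles. For $f\in\Omega^-$, let $f+Tf$ be the unique closed form orthogonal to $\cH^+$ with anti-self-dual part $f$. Solving $f=\mu(\om_\alpha+Tf)$ deforms $\om_\alpha$ to a harmonic self-dual form for $\mu$. Its $\Lambda^+$ part is $\om_\alpha+T(\mu\om_\alpha)+O(\mu^2)$.

The operator $T$ is pseudodifferential of order zero. On $\R^4$ its kernel is a nonzero multiple of $|y|^{-4}$ times the reflection in $y^\perp$. Hence $T(x,y)$ is invertible for $y\ne x$ near $x$.

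Let $l=\min(b^+,2)$. The forms $\om_1,\dots,\om_l$ are pointwise independent on a dense set. This follows from unique continuation, since $\om_2=f\om_1$ on an open set where $\om_1\neq0$ forces $df=0$. Taking $\mu$ supported near such a point close to $x$, we see that $\mu\mapsto(T(\mu\om_\alpha)(x))_{\alpha\le l}$ is onto $(\Lambda^+_x)^l$. By compactness, a finite dimensional space of maps $\mu$ suffices for all $x$. By Sard's theorem, the deformed section of $(\Lambda^+)^l$ is transverse to zero for almost every small $\mu$ in this space. For $l=2$ this means that it has no zeros.
\end{proof}

\section{The self-dual curvature along the flow}\label{sec:sd}

If $\e$ vanishes at some time, then the solution is a fixed instanton from that time on. Otherwise we have the following statement. It shows that a bubbling solution has $\nu\to0$, so that $F^+$ lies almost entirely in the lowest modes of $D^+D^*$.

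\begin{prop}\label{prop:freq}
Suppose that $\e(0)\le\e_1$ and that $\e$ never vanishes.
\begin{itemize}
\item[(i)] $\nu(t)$ has a finite limit $\nu_\infty$.
\item[(ii)] Suppose that $\int_0^\infty\tau<\infty$, and that all balls of some fixed radius carry energy at most $\e_1^2$ for all large $t$. Then $A(t)$ converges in $C^\infty$.
\item[(iii)] If $\nu_\infty>0$, then $A(t)$ converges exponentially in $C^\infty$ to an instanton.
\end{itemize}
\end{prop}

\begin{proof}
Let $b=D^*F=2D^*F^+$. Then $\partial_tb=-2D^*D^+b+b\#F^+$, where $\#$ denotes a bilinear algebraic expression. Also $\tau^2=2\int\ip{D^+b}{F^+}\le2\e\|D^+b\|_2$. Hence
\[
\ddt\tau^2\le-4\|D^+b\|_2^2+C\|F^+\|_\infty\tau^2\le-\frac{\tau^4}{\e^2}+C\|F^+\|_\infty\tau^2 .
\]
Combining this with \eqref{eq:energy} and \eqref{eq:sup}, we obtain
\[
\ddt\nu^2\le C\e(t-1)\,\nu^2\qquad\text{for }t\ge1 .
\]
In particular,
\begin{equation}\label{eq:almostmono}
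\nu(t)\le C\nu(s)\quad\text{and}\quad\tau(t)\le C\tau(s)\qquad\text{for }1\le s\le t\le s+2 .
\end{equation}
Therefore, for $t\ge3$,
\[
\ddt\nu^2\le C\int_{t-2}^{t-1}\nu^2\e\,ds=2C\big(\e(t-2)-\e(t-1)\big).
\]
The right side is integrable in $t$, which proves (i).

Under the hypotheses of (ii), (F3) and \eqref{eq:almostmono} give $\|\nabla^l\partial_tA\|_\infty\le C_l\tau(t-1)$ for all $l$ and all large $t$. These bounds are integrable, so $A(t)$ converges smoothly.

If $\nu_\infty>0$, then $\e$, $\tau$ and $\|F^+\|_\infty$ decay exponentially. Choose $T$ so large that the right side of \eqref{eq:local} has integral at most $\e_1^2/2$ over $[T,\infty)$. Then choose $\rho$ so small that all balls of radius $2\rho$ carry energy at most $\e_1^2/2$ at time $T$. Now (ii) applies, and its proof gives an exponential rate.
\end{proof}

\section{Bubble dynamics}\label{sec:bubble}

We call a connection \emph{tame} if $\|F^+\|_\infty\le2C_1\e$. A \emph{slow sequence} is a sequence of tame connections on $P$ with $\e\to0$ and $\nu\to0$. After passing to a subsequence, it has a limit $I$ as in (F1). We say that it \emph{collapses} if $I$ is flat.

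In Sections \ref{ss:scale}--\ref{ss:poh} we fix a collapsing slow sequence. We drop its index and pass to subsequences freely. Constants may depend on the sequence, but not on the index.

\subsection{Choice of a scale and a gauge}\label{ss:scale}

The energy concentrates at no more than $k$ points, so $\la\to0$. Take the centers of $k$ balls realizing $\la$, and keep one center from each group whose mutual distances are $O(\la)$. We obtain points $x_i$ with $\dist(x_i,x_l)/\la\to\infty$ for $i\ne l$. Rescaled by $\la$ about $x_i$, the sequence converges to an instanton $I_i$ on $\R^4$ together with atoms, of total energy $8\pi^2k_i$. We discard the points with $k_i=0$.

By the definition of $\la$, the integer $\sum k_i$ lies in $[k-\frac12,k]$. So it equals $k$, and no energy is lost in these limits. Moreover,
\begin{equation}\label{eq:nonflat}
\text{at least one $I_i$ is not flat.}
\end{equation}
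Otherwise all the energy would sit in at most $k$ atoms, and $k$ balls of radius $\la/2$ would carry almost all of it. If $k=1$, there is one point $x=x_1$, and there are no atoms. The minimality of $\la$ then shows that $I_1$ is the standard instanton with center $0$ and scale $1$. In that case we write $p=\lim x$.

Let $\eta>0$ be small. By (F1), we can choose $R\ge1$ with the following properties, far enough along the sequence:
\begin{itemize}
\item the atoms lie in $\{|y|<R/2\}$;
\item the energy outside $\bigcup B_{R\la}(x_i)$ is at most $\eta^2$;
\item on each annulus $B_{2R\la}(x_i)\setminus B_{R\la}(x_i)$ there is a connection form $a'$ with $\|a'\|_4+\|\nabla a'\|_2\le\eta$.
\end{itemize}
Cut off $a'$ near the inner boundary, and fill in each ball with the product connection. This yields a connection $\hat A$, equal to $A$ outside $\bigcup B_{2R\la}(x_i)$, whose curvature satisfies $\|\hat F\|_2\le C\eta$. By Lemma \ref{lem:gauge},
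\[
\hat A=d+a,\qquad d^*a=0,\qquad \|a\|_{W^{1,2}}\le C\eta,
\]
with $C$ independent of $\eta$ and $R$. We fix $\eta$ so small that $a\wedge a$ can be absorbed in the elliptic estimates below.

Let $\zeta$ vanish on $\bigcup B_{2R\la}(x_i)$ and equal $1$ outside $\bigcup B_{3R\la}(x_i)$, with $|\nabla\zeta|\le C/\la$. In the above trivialization $\zeta F$ is a $\g$-valued form on $M$. Let $\psi$ be the $L^2$-projection of $\zeta F^+$ onto $\cH^+\otimes\g$, and set
\[
h=\zeta F-da=a\wedge a+(\zeta F-\hat F),\qquad r=\la+\min_i\dist(\cdot,x_i).
\]
Since $da$ is orthogonal to harmonic forms,
\begin{equation}\label{eq:proj}
\int_M\ip{\psi}{\beta}=\int_M\ip{h}{\beta}\qquad\text{for all }\beta\in\cH^+\otimes\g .
\end{equation}

\subsection{Error estimates}

\begin{lem}\label{lem:err}
We have $\e\le C\la^2$, $\|h\|_1\le C\la^2$, and
\begin{gather}
\|\zeta F^+-\psi\|_4\le C(\tau+\e\la),\qquad \|\zeta F^+-\psi\|_{8/3}\le C(\tau+\e\la^{3/2}),\label{eq:close}\\
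\|\psi\|_2^2=\e^2+O(\tau^2+\e^2\la^3).\label{eq:norm}
\end{gather}
\end{lem}

\begin{proof}
For $q\le2$, H\"older's inequality gives $\|\hat F^+\|_q\le C(\la^{4/q-2}+\e)$. Since $b_1=0$, the operator $d^*+d^+$ is injective. So for $q=\frac43$ and $q=\frac87$,
\[
\|a\|_{W^{1,q}}\le C\|\hat F^+\|_q+C\|a\|_4\|a\|_{W^{1,q}} .
\]
After absorbing the last term, we get $\|a\|_2\le C(\la+\e)$ and $\|a\|_{8/5}\le C(\la^{3/2}+\e)$. In particular $\|h\|_1\le C(\la^2+\e^2)$.

By tameness,
\[
|d^*(\zeta F^+)|\le|D^*F^+|+C\e\,(|a|+|\nabla\zeta|).
\]
The Hodge estimate $\|\zeta F^+-\psi\|_{W^{1,q}}\le C\|d^*(\zeta F^+)\|_q$, with $q=2$ and $q=\frac85$, now gives \eqref{eq:close} up to an additional term $C\e^2$. Since $\|(1-\zeta)F^+\|_2\le C\e\la^2$, it follows that $\|\psi\|_2=(1+o(1))\e$.

Taking $\beta=\psi$ in \eqref{eq:proj} gives $\e\le C(\la^2+\e^2)$. Hence $\e\le C\la^2$, and the additional terms are absorbed. Finally, \eqref{eq:norm} follows from
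\[
\e^2-\|\psi\|_2^2=\int_M(1-\zeta^2)|F^+|^2+\|\zeta F^+-\psi\|_2^2 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:decay}
For $s\ge\la$, let $\Sigma_s=\{s\le r\le2s\}$. Then
\[
\|F\|_{L^2(\Sigma_s)}+\|\nabla a\|_{L^2(\Sigma_s)}+s^{-1}\|a\|_{L^2(\Sigma_s)}\le C\la^2s^{-2},\qquad \|h\|_{L^1(\Sigma_s)}\le C\la^4s^{-2}.
\]
\end{lem}

\begin{proof}
This is clear for $s\le10R\la$. For larger $s$, cover $\Sigma_s$ by a bounded number of balls $B$, of radius comparable to $s$, such that $\zeta=1$ on $2B$.

By Lemma \ref{lem:err}, $\|d^+a\|_1\le C\la^2$. The Green kernel of $d^*+d^+$ is $O(\dist^{-3})$, so Minkowski's inequality gives
\[
\|a\|_{L^{8/7}(2B)}\le C\la^2s^{1/2}.
\]
On $2B$ we have $d^*a=0$ and $d^+a=F^+-(a\wedge a)^+$, with $|F^+|\le C\la^2\le C\la^2s^{-4}$. Apply the $W^{1,q}$ estimate to cutoffs of $a$, successively for $q=\frac87,\frac85,2$, and absorb the quadratic term each time. This gives
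\[
\|\nabla a\|_{L^2(B)}+\|a\|_{L^4(B)}\le C\la^2s^{-2}.
\]
The lemma follows, since $F=da+a\wedge a$ and $h=a\wedge a$ on $B$.
\end{proof}

Summing over dyadic values of $s$ and using H\"older's inequality, we obtain
\begin{equation}\label{eq:weights}
\begin{gathered}
\|rF\|_2\le C\la,\qquad\|r^2F\|_2\le C\la^{3/2},\qquad\|rF\|_{8/7}+\|r^2F\|_{8/5}\le C\la^2,\\
\|rh\|_1\le C\la^3,\qquad\|r^2h\|_1\le C\la^{7/2}.
\end{gathered}
\end{equation}
In the same way, for $L\ge1$,
\begin{equation}\label{eq:tails}
\la^{-2}\int_{r\ge L\la}r^2|F|^2+\la^{-3}\int_{r\ge L\la}r|h|\le \frac CL .
\end{equation}

\subsection{The projection onto the harmonic forms}

For a single bubble we can compute $\psi$. The leading term is the obstruction of \cite{T84,D86}. We identify nearby fibers of $\Lambda^+$ by parallel transport.

\begin{lem}\label{lem:proj}
Let $k=1$. There is $m\in\Lambda^+_p\otimes\g$, equal to $2\pi^2$ times an isometry, such that $\la^{-2}h^+\rightharpoonup m\,\delta_p$ and
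\begin{equation}\label{eq:psi}
\psi=\la^2\sum_\alpha\om_\alpha\otimes m(\om_\alpha(x))+o\Big(\la^2\big(\sqrt{K(x)}+\la\big)\Big).
\end{equation}
Consequently,
\begin{equation}\label{eq:eps}
\e=(2\pi^2+o(1))\la^2\sqrt{K(x)}+o(\la^3).
\end{equation}
\end{lem}

\begin{proof}
Pull back by $y\mapsto\exp_x(\la y)$. By Lemma \ref{lem:decay}, $a$ converges weakly in $W^{1,2}_{loc}(\R^4)$ to a form $\tilde a$. Then $h^+$ converges weakly in $L^2_{loc}$ to $-d^+\tilde a$.

On $\{|y|>3R\}$, the form $\tilde a$ is an instanton in Coulomb gauge with small $L^4$ norm. It is therefore smooth there, and $|\tilde a|\le C|y|^{-3}$ for large $|y|$ by Lemma \ref{lem:decay} and interior estimates. It is also gauge equivalent there to the standard instanton. Indeed, both are limits of the same sequence in two gauges, and the transition maps are bounded in $W^{1,4}_{loc}$.

Thus $\tilde a=u^{-1}a_0u+u^{-1}du$, with $a_0$ as in \eqref{eq:bpst} and $|du|\le C|y|^{-3}$. So $u$ tends to a constant, which we absorb into $m$. Then $u=\exp v$ with $v=O(|y|^{-2})$, and
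\[
\tilde a=a_0+dv+O(|y|^{-5}).
\]

Let $\beta$ be a closed, self-dual, $\g$-valued form on $\R^4$ with affine coefficients. Using Stokes' theorem twice and $d\iota_ym=2m$, we get
\begin{align*}
-\int_{B_L}\ip{\beta}{d^+\tilde a}&=-\int_{\partial B_L}\langle\beta\wedge a_0\rangle+O(L^{-1})\\
&=\frac{2}{\pi^2L^2(1+L^2)}\int_{B_L}\ip{\beta}{m}+O(L^{-1})\ \longrightarrow\ \ip{\beta(0)}{m}
\end{align*}
as $L\to\infty$. For constant $\beta$, this and \eqref{eq:tails} give $\la^{-2}h^+\rightharpoonup m\delta_p$.

Next, the components of $\om_\alpha(\exp_x\la y)/(\sqrt{K(x)}+\la)$ are bounded by $C(1+|y|)$. They converge locally uniformly to those of a closed self-dual affine form. Hence \eqref{eq:psi} follows from \eqref{eq:proj} and \eqref{eq:tails}. Taking norms and using \eqref{eq:norm} gives \eqref{eq:eps}.
\end{proof}

\subsection{The Pohozaev identities}\label{ss:poh}

The vector fields below may depend on the index of the sequence.

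\begin{lem}\label{lem:poh}
\begin{itemize}
\item[(i)] If $|X|\le Cr$ and $|\nabla X-\mathrm{Id}|\le Cr^2$, then
\[
\cP(X)=-4\e^2+O(\la^2\tau+\e\la^3).
\]
\item[(ii)] If $X$ is as in \textup{(i)} and $|L_X\psi-3\psi|\le C\e r^2$, then
\[
\cP(X)=-6\e^2+O(\la^2\tau+\e\la^{7/2}).
\]
\item[(iii)] If $k=1$, $|X|\le C$ and $|\nabla X|\le Cr$, then
\[
\cP(X)=-2\la^2\ip{\nabla_X\psi(x)}{m}+o(\e\la^2).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\beta=L_X\psi=d\iota_X\psi$. Then $|\beta|\le C\e$ and $\beta^-=H_X\psi$. Since $\beta$ is closed, $\int\langle\beta\wedge da\rangle=0$, that is,
\[
\int_M\ip{\beta^-}{\zeta F-h}=\int_M\ip{\beta^+}{\zeta F-h}.
\]
Since $\beta$ is exact, it is orthogonal to $\psi$. Combining these facts with Lemma \ref{lem:stress}, we find
\[
\tfrac12\cP(X)=-\int_M\ip{L_X\psi}{h^+}+E_1+E_2+E_3+E_4,
\]
where
\begin{align*}
E_1&=\int_M(1-\zeta^2)\ip{H_XF^+}{F^-}, & E_2&=\int_M\ip{H_X(\zeta F^+-\psi)}{\zeta F^-},\\
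E_3&=\int_M\ip{\beta}{\zeta F^+-\psi}, & E_4&=\int_M\ip{H_X\psi}{h}.
\end{align*}

In cases (i) and (ii), $|H_X|\le Cr^2$. By tameness, Lemma \ref{lem:err} and \eqref{eq:weights},
\[
|E_1|\le C\e\la^4,\qquad|E_2|+|E_3|\le C\la^2(\tau+\e\la^{3/2}),\qquad|E_4|\le C\e\la^{7/2}.
\]
In (i), $L_X\psi=2\psi+O(\e r)$, and in (ii), $L_X\psi=3\psi+O(\e r^2)$. Both formulas now follow from $\int\ip{\psi}{h^+}=\|\psi\|_2^2$, \eqref{eq:norm} and \eqref{eq:weights}.

In case (iii), $|H_X|\le Cr$, so $|E_1|+|E_4|\le C\e\la^3$. Interpolating between \eqref{eq:close} and tameness gives $\|\zeta F^+-\psi\|_8=o(\e)$. Hence $E_2$ and $E_3$ are $o(\e\la^2)$. Finally, $L_X\psi=\nabla_X\psi(x)+O(\e r)$, and Lemma \ref{lem:proj} applies.
\end{proof}

\subsection{A {\L}ojasiewicz inequality}

\begin{prop}\label{prop:loj}
Consider a collapsing slow sequence with $\e>0$.
\begin{itemize}
\item[(i)] If $k=1$ and $K(p)>0$, then $\tau\ge c\,\e^{3/2}$.
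\item[(ii)] If $k=1$, $K(p)=0$ and \textup{(H)} holds, then $\tau\ge c\,\e^{5/3}$.
\item[(iii)] If $b^+=1$ and $K>0$ on $M$, then $\tau\ge c\,\e^{3/2}$ for every $k$.
\end{itemize}
\end{prop}

\begin{proof}
Let $k=1$, and let $X$ be a cutoff of $\frac12\nabla\dist(\cdot,x)^2$. Then $|\cP(X)|\le C\|rF\|_2\tau\le C\la\tau$. By Lemma \ref{lem:poh}(i),
\begin{equation}\label{eq:scaling}
\e\le C(\la\nu+\la^3).
\end{equation}
In case (i), $\e\asymp\la^2$ by \eqref{eq:eps}. So \eqref{eq:scaling} gives $\nu\ge c\la\ge c\,\e^{1/2}$.

In case (ii), $\psi/\e\to\om\otimes\xi$ with $|\xi|=1$. Both $\nabla\om(p)$ and $m$ are onto, so there is $v\in T_pM$ with $\ip{m(\nabla_v\om(p))}{\xi}\ne0$. Apply Lemma \ref{lem:poh}(iii) to fields bounded in $C^2$ with $X(x)\to v$ and $\nabla X(x)=0$. Since $|\cP(X)|\le C\tau$, we get $\la^2\le C\nu$. Then \eqref{eq:scaling} gives $\e\le C\nu^{3/2}$.

In case (iii), it suffices to prove $\nu\ge c\la$, because $\e\le C\la^2$. Suppose instead that $\nu/\la\to0$. By \eqref{eq:nonflat}, we can choose $i$ such that $I=I_i$ is not flat. Let $q=\lim x_i$.

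Consider the components of $\e^{-1}F^+(\exp_{x_i}\la y)$ in an orthonormal frame. They define uniformly bounded self-dual forms. Applying the rescaled operator $D^*$ to them gives forms of $L^2$ norm $\nu/(2\la)\to0$. By elliptic estimates, they converge in $L^2_{loc}$, away from the atoms, to a bounded self-dual form $\Phi$ with $D_I^*\Phi=0$. Since $\Phi$ is bounded, this equation holds on all of $\R^4$.

Write $\Phi=\sum_{l=1}^3e_l\otimes\Phi_l$, where $e_1,e_2,e_3$ is a constant orthonormal basis of $\Lambda^+$ and $e_1$ is parallel to $\om(q)$. We have $\psi/\e\to\om\otimes\xi$ with $|\xi|=1$. By \eqref{eq:close}, the $L^4(dy)$ norm of $(\zeta F^+-\psi)/\e$ is at most $C(\nu+\la)/\la\le C$. Hence
\[
|\Phi_2|,\quad|\Phi_3|,\quad|\Phi_1|-|\om(q)|\quad\text{belong to }L^4(\{|y|>3R\}).
\]
Since $F_I^+=0$, the Weitzenb\"ock formula gives $\nabla_I^*\nabla_I\Phi_l=0$. So each $|\Phi_l|^2$ is subharmonic, and $\Phi_2=\Phi_3=0$. The equation $D_I^*(e_1\otimes\Phi_1)=0$ now says that $\Phi_1$ is parallel. It is nonzero, because $\om(q)\ne0$.

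Thus $F_I$ commutes with $\Phi_1$, which in $\mathfrak{su}(2)$ means that $F_I=f\otimes\Phi_1$. Here $f$ is a closed anti-self-dual form in $L^2(\R^4)$, so $f=0$. This contradicts the choice of $I$.
\end{proof}

We also record what happens to a slow sequence with $\e>0$ that does not collapse.
\begin{itemize}
\item If $k=1$, there are no atoms. The sequence converges modulo gauge in $W^{1,3}(M)$, and (F4) applies.
\item If $g$ is regular, there is no such sequence. Indeed, $F^+/\e$ is bounded, so as in the last proof it would converge in $L^2$ to an element of $\ker D_I^*$ of norm one.
\end{itemize}

\begin{cor}\label{cor:length}
Under the hypotheses of either theorem, there are $\e_0\in(0,\e_1]$, $\gamma\in(0,1)$ and $C$ such that every solution with $\e(0)\le\e_0$ satisfies $\e(t)\to0$ and
\[
\int_t^\infty\tau\le C\e(t)^{1-\gamma}\qquad\text{for all }t\ge0 .
\]
The measures $|F(t)|^2$ converge to a measure $\mu_\infty$, and for every smooth $\chi$,
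\begin{equation}\label{eq:limit}
\Big|\int_M\chi\,d\mu_\infty-\int_M\chi|F(t)|^2\Big|\le C\|\chi\|_{C^1}\e(t)^{1-\gamma}.
\end{equation}
\end{cor}

\begin{proof}
We claim that for suitable $\e_0,c,\gamma$, every tame connection with $0<\e\le\e_0$ satisfies $\nu\ge c\,\e^\gamma$. If not, there is a slow sequence with $\nu_j<\e_j^{1-1/j}/j$. This contradicts Proposition \ref{prop:loj} if it collapses, and the two remarks above if it does not.

Fix $t$, and let $e_l=\e(t+l)$ and $J_l=[t+l,t+l+1]$. If $l\ge1$ and $e_{l+1}>e_{l-1}/2$, then the solution is tame on $J_l$ by \eqref{eq:sup}. On such an interval,
\[
\tau\le C\tau^2\e^{-1-\gamma}=-C'\ddt\e^{1-\gamma}.
\]
On the remaining intervals we use $\int_{J_l}\tau\le e_l$. For $l\ge1$ this is at most $2(e_{l-1}-e_{l+1})$. Summing over $l$ gives the integral bound.

If $\e$ had a positive limit, the solution would eventually be tame with $\tau$ bounded below, which is impossible. Finally, \eqref{eq:limit} follows from \eqref{eq:moment}.
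\end{proof}

\subsection{The reduced dynamics}

Let $A(t)$ be a solution as in Corollary \ref{cor:length}. In this subsection we assume that $\e>0$, $\nu\to0$, and
\begin{equation}\label{eq:bubbling}
\mu_\infty=8\pi^2\sum_{p\in Z}k_p\delta_p
\end{equation}
for a finite set $Z$. Then $\e(t-1)\sim\e(t)$, so the solution is eventually tame, and every sequence of times tending to infinity gives a collapsing slow sequence. An estimate between quantities determined by $A(t)$ that holds along a subsequence of every such sequence holds for all large $t$. We use this without further comment.

Let $N=2$ if $K>0$ on $Z$, and $N=3$ otherwise. The case $N=3$ arises only when $k=1$ and $b^+=1$. Let $\chi$ be smooth, positive outside $Z$, and equal to $\dist(\cdot,Z)^2$ near $Z$. Set
\[
X=\tfrac12\nabla\chi,\qquad \cI(t)=\int_M\chi|F(t)|^2 .
\]

\begin{prop}\label{prop:rate}
We have $\cI\asymp\la^2$ and $\e\asymp\la^N$. Moreover, $\e\,\cI^{-N/2}$ has a limit $Q\in(0,\infty)$, and
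\begin{equation}\label{eq:rate}
\cI\sim8N\int_t^\infty\e^2,\qquad\quad\cI^{1-N}\sim8N(N-1)Q^2t .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Comparison of the scales.} By Chebyshev's inequality, $\la^2\le C\cI$, and the points $x_i$ lie within distance $C\cI^{1/2}$ of $Z$. Lemma \ref{lem:err} for $N=2$, and \eqref{eq:eps} for $N=3$, then give
\[
\e\le C\la^2\,\cI^{(N-2)/2}.
\]
By Proposition \ref{prop:loj}, $\tau\ge c\,\e^{2-1/N}$, so $\int_t^\infty\tau\le C\e^{1/N}$. By \eqref{eq:moment}, and since $\tau\le\e\le C\cI$,
\[
|\dot\cI|\le C\cI^{1/2}\tau+C\tau^2\le C\cI^{1/2}\tau .
\]
As $\cI\to0$, integration gives $\cI^{1/2}\le C\e^{1/N}$. Combining these bounds, we get $\cI\asymp\la^2$ and $\e\asymp\la^N$. In particular, $\dist(\cdot,Z)\le Cr$.

\emph{Step 2. The scaling identity.} By Step 1, $X$ satisfies the hypotheses of Lemma \ref{lem:poh}(i). If $N=3$, then $Z=\{p\}$ and $\om(p)=0$, so $L_X\om=3\om+O(r^2)$ and Lemma \ref{lem:poh}(ii) applies. In both cases,
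\begin{equation}\label{eq:PX}
\cP(X)=-2N\e^2\big(1+O(\la^{1/2})\big)+O(\la^2\tau).
\end{equation}
Hence, by \eqref{eq:moment},
\begin{equation}\label{eq:Idot}
\dot\cI=-8N\e^2\big(1+O(\la^{1/2})\big)+O(\cI\tau).
\end{equation}

\emph{Step 3. An almost monotone quantity.} Pointwise, $|\iota_XF^\pm|^2=\frac12|X|^2|F^\pm|^2$ and $|X|^2=\chi+O(r^4)$. So \eqref{eq:weights} gives
\[
\|\iota_XF\|_2\le(1+C\la)\sqrt{\cI/2}.
\]
Applying the Cauchy--Schwarz inequality to $\cP(X)$ in \eqref{eq:PX}, we obtain
\[
\nu^2\ge8N^2(1-C\la^{1/2})\,\e^2/\cI .
\]
Together with \eqref{eq:energy} and \eqref{eq:Idot}, this yields
\[
\ddt\log\big(\e\,\cI^{-N/2}\big)\le C\la^{1/2}\nu^2+C\tau\le-C'\ddt\e^{1/6}+C\tau .
\]
The right side is integrable, and $\e\,\cI^{-N/2}\asymp1$ by Step 1. So the limit $Q$ exists and is positive.

Finally, since $\tau$ is integrable, an integrating factor tending to $1$ removes the last term of \eqref{eq:Idot}. We obtain a function $\mathcal J\sim\cI$ with
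\[
\dot{\mathcal J}\sim-8N\e^2\sim-8NQ^2\mathcal J^N .
\]
Integrating these two relations gives \eqref{eq:rate}.
\end{proof}

\begin{prop}\label{prop:const}
Let $k=1$ and $Z=\{p\}$. Then $\la$, $\dist(x,p)$ and $\e$ behave as in Theorem \ref{thm:one}\textup{(ii)} if $N=2$, and as in Theorem \ref{thm:one}\textup{(iii)} if $N=3$.
\end{prop}

\begin{proof}
Let $y:M\to T_pM$ be a smooth extension of the normal coordinates at $p$. Define the corrected center of mass
\[
z(t)=\frac1{8\pi^2}\int_My\,|F(t)|^2-\frac1{4\pi^2}\int_t^\infty\!\!\int_My\,|D^*F|^2 .
\]
The second term is $O(\e^2)$. By the convergence to the standard instanton and \eqref{eq:tails},
\begin{equation}\label{eq:center}
y(x)=z+o(\la),\qquad\cI=16\pi^2\la^2+8\pi^2|z|^2+o(\la^2).
\end{equation}
We have $|\nabla^2y|\le C\dist(\cdot,p)\le Cr$. So \eqref{eq:moment} and Lemma \ref{lem:poh}(iii) give
\begin{equation}\label{eq:zdot}
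8\pi^2\dot z^i=2\cP(\nabla y^i)=-4\la^2\ip{\nabla_i\psi(x)}{m}+o(\e\la^2).
\end{equation}

Let $N=2$. Then $\e\asymp\la^2\asymp1/t$, so $\dot z=O(t^{-2})$ and $z=O(1/t)=o(\la)$. By \eqref{eq:center} and \eqref{eq:eps},
\[
\cI\sim16\pi^2\la^2,\qquad\e\sim2\pi^2\sqrt{K(p)}\,\la^2 .
\]
Thus $Q=\sqrt{K(p)}/8$, and \eqref{eq:rate} gives $\cI\sim4/(K(p)t)$. These are the assertions of (ii).

Let $N=3$, and put $B=\nabla\om(p)$. Then $\om(x)=Bz+o(\la)$. By Lemma \ref{lem:proj},
\[
\psi=\la^2\,\om\otimes m(Bz)+o(\la^3),\qquad\e=2\pi^2\la^2|Bz|+o(\la^3).
\]
Therefore \eqref{eq:zdot} becomes
\begin{equation}\label{eq:ode}
\dot z=-2\pi^2\la^4B^TBz+o(\la^5).
\end{equation}
It follows that $\ddt|z|^2\sim-\e^2/\pi^2$. Comparing with \eqref{eq:rate}, we get $8\pi^2|z|^2\sim\cI/3$. Then \eqref{eq:center} gives
\[
|z|^2\sim\la^2\sim\frac{\cI}{24\pi^2}.
\]
By \eqref{eq:rate} again, $t^{1/4}\la$ has a limit $\ell>0$.

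Set $w(s)=e^{s/4}z(e^s)$. Then $|w|\to\ell$, and by \eqref{eq:ode},
\[
w'=\big(\tfrac14-2\pi^2\ell^4B^TB\big)w+o(1).
\]
A bounded solution of a scalar equation $f'=\kappa f+o(1)$ with $\kappa\ne0$ tends to zero. Hence $w$ approaches the kernel of the symmetric matrix above, and this kernel is nontrivial. So $\sigma^2=(8\pi^2\ell^4)^{-1}$ is an eigenvalue of $B^TB$, and $|Bz|\sim\sigma|z|$. These are the assertions of (iii).
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take $\e_0$ from Corollary \ref{cor:length}. If $\e$ vanishes at some time, or if $\nu_\infty>0$, then (i) holds by Proposition \ref{prop:freq}. Otherwise $\nu\to0$, and every sequence of times tending to infinity is slow. Since $g$ is regular, it collapses, so \eqref{eq:bubbling} holds.

By Lemma \ref{lem:decay}, $\int\dist(\cdot,Z)^2|F|^2=\cI+O(\la^4)$. Proposition \ref{prop:rate} with $N=2$ now gives (ii), with $\Theta=(16Q^2)^{-1}$.
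\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
\emph{Step 1. The trichotomy.} As in the last proof, either (i) holds or $\nu\to0$ with $\e>0$. In the latter case, (F1) shows that $\mu_\infty$ either has no atoms or equals $8\pi^2\delta_p$.

If $\mu_\infty$ has no atoms, then all balls of some fixed radius carry energy at most $\e_1^2$ for large $t$. Then (i) follows from Proposition \ref{prop:freq}(ii) and Corollary \ref{cor:length}. If $\mu_\infty=8\pi^2\delta_p$, then Proposition \ref{prop:const} gives (ii) or (iii).

\emph{Step 2. The maximum of the curvature.} By Section \ref{ss:scale}, the rescaled connections converge to the standard instanton without loss of energy. Hence there is $c\in(0,1)$ such that, for large $t$, all balls of radius $2c\la(t)$ carry energy at most $\e_1^2/2$ at time $t$. By \eqref{eq:local}, all balls of radius $c\la(t)$ carry energy at most $\e_1^2$ during $[t-\la^2,t]$.

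So (F3) gives $\|\nabla^lF\|_\infty\le C_l\la^{-2-l}$. The convergence is therefore locally smooth, and by \eqref{eq:tails}, $\la^2|F|$ is uniformly small where $r/\la$ is large. Thus $\la^2\|F\|_\infty\to\sqrt{48}$, which gives the stated constants.

\emph{Step 3. Both rates occur.} Let $U$ be a small closed coordinate ball centered at a given point $p_0$. For $q\in U$, place the form \eqref{eq:bpst} at $q$ with scale $\la_0$, in normal coordinates, and cut it off at a fixed radius. Since $U$ is contractible, this gives a continuous family of smooth connections $A_q$ on $P$. As $\la_0\to0$, we have $\|F_{A_q}^+\|_2\to0$ and $|F_{A_q}|^2\rightharpoonup8\pi^2\delta_q$, uniformly in $q$.

Let $\mu_\infty(q)$ be the limit measure of the solution starting from $A_q$. On bounded time intervals the flow depends continuously on its initial data; see \cite{DaW}. So by \eqref{eq:limit}, $\mu_\infty(q)$ is continuous in $q$, and it is uniformly close to $8\pi^2\delta_q$ when $\la_0$ is small.

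The set of $q$ of type (i) is open, because point masses form a closed set of measures. Next, \eqref{eq:eps} applied to a sequence of instantons shows that their energy densities cannot converge to $8\pi^2\delta_p$ if $K(p)>0$. Hence the set of $q$ of type (ii) is open. It is also nonempty for small $\la_0$, since $K>0$ on a dense set.

Suppose that no $q\in U$ is of type (iii). By connectedness, every $q$ is then of type (ii). The blow-up point is a continuous function of $q$, uniformly close to the identity. By degree theory, it takes the value $p_0$.

If $K(p_0)>0$, we choose $U$ so that $K>0$ on a neighborhood of $U$. Then type (iii) is excluded for small $\la_0$, and $p_0$ occurs in (ii). If $K(p_0)=0$, then $p_0$ cannot occur in (ii), so some $q\in U$ is of type (iii). Its blow-up point is as close to $p_0$ as we wish, if $U$ and $\la_0$ are small.
\end{proof}

\end{document}
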